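\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\def\fg{{\mathfrak{g}}}
\def\fn{{\mathfrak{n}}}
\def\BC{{\mathbb{C}}}
\def\BN{{\mathbb{N}}}
\def\BQ{{\mathbb{Q}}}
\def\BR{{\mathbb{R}}}
\def\BZ{{\mathbb{Z}}}
\def\CA{{\mathcal{A}}}
\def\CB{{\mathcal{B}}}
\def\CD{{\mathcal{D}}}
\def\CI{{\mathcal{I}}}
\def\CK{{\mathcal{K}}}
\def\CS{{\mathcal{S}}}
\def\CV{{\mathcal{V}}}
\def\ch{\operatorname{ch}}
\def\sg{\operatorname{sg}}
\def\Exp{\operatorname{Exp}}

\begin{document}

\title{Slope subalgebras are quantum Borcherds algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

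\begin{abstract}
We describe by generators and relations all slope subalgebras of the quantum loop algebra of any
symmetrizable Kac-Moody algebra or any quiver: each is the positive half of the Drinfeld-Jimbo quantum
group of a Borcherds algebra. For a quiver, this is the part of the Maulik-Okounkov Lie algebra on which
the slope is integral. As a consequence, PBW bases labelled by standard Lyndon words exist for arbitrary
weights in all these types, including the quantum toroidal ones. The key ingredient is a Plancherel
formula which shows that the Drinfeld pairing is positive definite in all symmetric and affine types.
\end{abstract}

\maketitle


\section{Introduction}

\subsection{Summary}
\

Lyndon words turn an order on the generators of a Lie algebra into a basis~\cite{LR}. For a simple Lie
algebra $\fg$, the same words label a PBW basis of $U_q(\fn^+)$, see~\cite{L}. This was carried over to the
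Drinfeld half of the quantum loop algebra in~\cite{NT}. It was then extended in~\cite{KKMT} to the orders
which place a generator $e_{i,d}$ according to the ratio $d/c_i$, for any positive integer weights $c_i$:
\begin{equation}\label{eq:pbw intro}
  U_q(L\fn^+)\ =\bigoplus_{\ell_1\geq\dots\geq\ell_k \text{ standard Lyndon loop words}}
  \BQ(q)\cdot e_{\ell_1}\dots e_{\ell_k}\,.
\end{equation}
The proof matches the $e_\ell$ with the root vectors of~\cite{B}, so it rests on the fact that the loop algebra
of $\fg$ is again a Kac-Moody algebra, up to the center. This fails as soon as $\fg$ is affine, that is, for
quantum toroidal algebras.

\medskip
\noindent
For a symmetrizable Kac-Moody algebra, or for a quiver, with vertex set $I$, the role of $U_q(L\fn^+)$ is
played by a shuffle algebra $\CS$. Negu\c{t}~\cite{N4,N6} attached a \emph{slope subalgebra}
$\CB_p\subset\CS$ to each $p\in\BR^I$ and showed that
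\begin{equation}\label{eq:factor intro}
  \CS\ \simeq\ \bigotimes_{\tau\in\BR}^{\rightarrow}\CB_{p+\tau c}
  \qquad\text{for any weights } c\in\BR_{>0}^I\,.
\end{equation}
This reduces the construction of PBW bases, and the factorization of the universal $R$-matrix, to the
structure of the algebras $\CB_p$. For quivers, they are the algebraic counterparts (see~\cite{N4,Z}) of the
wall subalgebras that govern the quantum difference equation of~\cite{OS}, and one expects them to be
$q$-deformations of subalgebras of the Maulik-Okounkov Lie algebra~\cite{MO}. However, $\CB_p$ is defined by
growth conditions on rational functions. Outside finite type, a presentation was known, as far as we are aware,
only for the Jordan quiver~\cite{FHHSY} and for cyclic quivers~\cite{N1,N2}, cf.~\cite{FT}. Our main result
gives one in general.

\begin{theorem}\label{thm:main}
For any symmetrizable Kac-Moody algebra or any quiver, and for any $p\in\BR^I$, there is an isomorphism of
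graded twisted bialgebras
  $$\CB_p\ \simeq\ U_q(\fn_p)\,,$$
where $\fn_p$ is the positive part of a Borcherds algebra. Any homogeneous basis of the primitive elements
of $\CB_p$ is a set of Chevalley generators. The real simple roots are the simple roots of the system of real
roots $\alpha$ with $p\cdot\alpha\in\BZ$.
\end{theorem}

For a quiver $Q$, we identify $\fn_p$ completely. Let $\fn_Q=\bigoplus_n\fn_{Q,n}$ be the BPS Lie algebra of
the preprojective algebra of $Q$. After an extension of scalars, it is the positive half of the
Maulik-Okounkov Lie algebra, by~\cite{BD} (see also~\cite{SV}).

\begin{theorem}\label{thm:quiver}
For any quiver $Q$, possibly with loops, and any $p\in\BR^I$, we have
  $$\fn_p\ \simeq\bigoplus_{p\cdot n\in\BZ}\fn_{Q,n}\,.$$
In particular, $\CB_0$ is the Drinfeld-Jimbo quantization of $\fn_Q$.
\end{theorem}

Together with~\eqref{eq:factor intro}, Theorem~\ref{thm:main} yields a basis of the form~\eqref{eq:pbw intro}
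for all weights and in all these types (Theorem~\ref{thm:pbw}). Its letters are the primitive elements of the
slope subalgebras. For generic $p$, every factor of~\eqref{eq:factor intro} lives on a single ray, and a
nontrivial factor is:
\begin{itemize}[leftmargin=0.7cm]
\item a polynomial ring in one variable, if the ray has positive norm;
\item a polynomial ring, that is, half of a Heisenberg algebra, if the ray is isotropic;
\item a free associative algebra, if the ray has negative norm.
\end{itemize}
For quantum toroidal algebras of every affine type, this gives orthogonal PBW bases and a product formula for
the canonical tensor (Corollary~\ref{cor:affine}). In types $ADE$, all the $\CB_p$ are listed in
Corollary~\ref{cor:ade}.

\medskip
\noindent
Two limitations should be stated. First, as in~\cite{N6}, the quantum loop algebra is taken modulo the radical
of the Drinfeld pairing. This agrees with Drinfeld's presentation in finite type~\cite{NT} and when all
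off-diagonal Cartan entries are $0$ or $-1$, see~\cite{N5}. Second, for other Cartan matrices we do not compute
the number of imaginary generators of $\fn_p$.

\medskip
\noindent
Our model is the theorem of Sevenhant and Van den Bergh~\cite{SVdB} that Hall algebras of quivers are quantum
Borcherds algebras, which rests on the positivity of Green's form. We obtain the required positivity from a
Plancherel formula (Theorem~\ref{thm:plancherel}). In rank one, formulas of this kind go back to~\cite{HO,BCPS},
and expansions of the shuffle pairing in residues along strings appear in~\cite{N3,N5}. What we add is the
Hermitian structure in which every term is positive, and the treatment of unequal root lengths. The formula
needs a divisibility condition on the root lengths. We remove this condition from Theorem~\ref{thm:main} by an
argument in the spirit of~\cite{Bo2}, which uses positivity only on isotropic rays. Generation of slope
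subalgebras by primitive elements is also considered in~\cite{Z}.

Theorem~\ref{thm:quiver} needs in addition the graded dimension of $\CB_p$, predicted for $p=0$ in~\cite{N4}.
We include a short derivation from Hua's formula. The appearance of that formula as the Hilbert series of a
shuffle algebra is due to~\cite{MW}, see also~\cite{JN1,JN2}.

\subsection{Outline}
\

\noindent
The paper is organized as follows:
\begin{itemize}[leftmargin=0.5cm]
\item In Section~\ref{sec:shuffle}, we set up shuffle algebras in a form that covers both Cartan matrices and
quivers, and recall the slope factorization.
\item In Section~\ref{sec:positivity}, we prove the Plancherel formula.
\item In Section~\ref{sec:weyl}, we show that the dimensions and signatures of slope subalgebras are governed by
Weyl group invariant multiplicities.
\item In Section~\ref{sec:borcherds}, we prove Theorem~\ref{thm:main} and construct the PBW bases.
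\item In Section~\ref{sec:quivers}, we prove Theorem~\ref{thm:quiver}.
\end{itemize}


\section{Shuffle algebras and slopes}\label{sec:shuffle}

The material of this Section is an adaptation of~\cite{N4,N6}. We include the proofs, since our setting is
slightly more general and our pairing is Hermitian.

\subsection{Weighted quivers}
\

We work over $\BC$, and fix a real transcendental number $q>1$. Let $\BN=\BZ_{\geq0}$. Consider a finite quiver
with vertex set $I$ and arrow set $\Omega$, where loops and multiple arrows are allowed. Let
$H=\Omega\sqcup\bar\Omega$ be the arrow set of its double.

\begin{definition}
A \underline{weighted quiver} is a quiver endowed with:
\begin{itemize}[leftmargin=0.7cm]
\item a positive integer $d_i$ for each $i\in I$;
\item a positive integer $D_h=D_{\bar h}$, divisible by $d_i$ and $d_j$, for each $h\colon i\to j$ in $H$;
\item a complex number $t_h=t_{\bar h}^{-1}$ of modulus $1$ for each $h\in H$, such that $t_h\ne t_{h'}$
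whenever $h\ne h'$ have the same source and the same target.
\end{itemize}
\end{definition}

Note that $t_h\neq1$ if $h$ is a loop. We put $q_i=q^{d_i}$, write $\alpha_i$ for the basis vectors of $\BZ^I$,
and set $|n|=\sum_i n_i$. Define a symmetric bilinear form on $\BZ^I$ by
  $$(\alpha_i,\alpha_j)=2d_i\delta_{ij}-\sum_{h\in H,\ h\colon i\to j}D_h\,.$$
We shall prove Theorem~\ref{thm:main} for all weighted quivers. Its two cases are:
\begin{itemize}[leftmargin=1.2cm]
\item[(KM)] Given a symmetrized Cartan matrix $(d_ia_{ij})$, join each pair of adjacent vertices by one arrow,
with $D_h=-d_ia_{ij}$ and $t_h=1$.
\item[(Q)] Given a quiver, take all $d_i$ and $D_h$ equal to $1$.
\end{itemize}
If $i$ carries a loop, then $(\alpha_i,\alpha_i)\leq0$. Otherwise we call $i$ \emph{real} and set
$s_i(n)=n-\frac{(n,\alpha_i)}{d_i}\alpha_i$. These reflections generate the Weyl group $W$. The \emph{real roots}
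are the $W$-translates of the $\alpha_i$ with $i$ real.

\subsection{The shuffle algebra}
\

Define $\zeta_{ij}=\omega_{ij}\eta_{ij}$, where
\begin{equation}\label{eq:zeta}
  \omega_{ij}\Big(\frac zw\Big)=\left(\frac{z-q_i^{-2}w}{z-w}\right)^{\delta_{ij}},\qquad
  \eta_{ij}\Big(\frac zw\Big)=\prod_{h\in H,\ h\colon i\to j}\frac{z-q^{D_h}t_hw}{z-t_hw}\,.
\end{equation}
Then $\zeta_{ij}(\infty)=1$ and $\zeta_{ij}(0)=q^{-(\alpha_i,\alpha_j)}$. All our variables have a color in $I$.
For two sets of variables $X,Y$, let $\zeta(X,Y)$ be the product of $\zeta_{ij}(z/w)$ over $z\in X$ and $w\in Y$,
where $i,j$ are the colors of $z,w$. We use $\omega(X,Y)$ and $\eta(X,Y)$ in the same way.

For $n\in\BN^I$, let $\Lambda_n$ be the ring of Laurent polynomials in $\{z_{ia}\}_{i\in I}^{1\leq a\leq n_i}$ that
are symmetric in each color. Set
  $$\CV_n=\CD_n^{-1}\Lambda_n\,,\qquad
    \CD_n=\prod_{h\in\Omega,\ h\colon i\to j}\ \prod_{(i,a)\ne(j,b)}(z_{ia}-t_hz_{jb})\,.$$
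We call $R\,\CD_n$ the \emph{numerator} of $R\in\CV_n$. The space $\CV=\bigoplus_n\CV_n$ is an associative algebra
under
  $$(R*R')(Z)=\sum_{Z=X\sqcup Y}R(X)\,R'(Y)\,\zeta(X,Y)\,.$$
It is graded by pairs $(n,d)$, where $n$ is the \emph{horizontal} degree and the \emph{vertical} degree $d$ is the
degree of homogeneity.

\begin{definition}
The \underline{shuffle algebra} $\CS\subset\CV$ is the subalgebra generated by the elements
$e_{i,k}=z_{i1}^k\in\CV_{\alpha_i}$, for $i\in I$ and $k\in\BZ$.
\end{definition}

In case (KM), this is the algebra $U_q(L\fn^+)$ of~\cite{N6}. In case (Q) with $q$ and $\{t_h\}_{h\in\Omega}$
algebraically independent, it is the algebra of~\cite{N3,N4}, up to changes of normalization which include a
twist of the product by a bicharacter.

For a total order $\prec$ on the variables, put $\zeta_\prec=\prod_{z\prec w}\zeta(z,w)$. Then $\CS_n$ is spanned by
the symmetrizations of the functions $(\text{monomial})\cdot\zeta_\prec$. In particular, $\CS_n$ is a
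$\Lambda_n$-module. The operation $R^\dagger(z)=\overline{R(1/\bar z)}$ sends $\zeta(z,w)$ to $\zeta(w,z)$, so it is
an antilinear anti-automorphism of $\CS$ with $e_{i,k}^\dagger=e_{i,-k}$.

\subsection{The coproduct and the pairing}
\

For $R\in\CV_n$, define
  $$\Delta(R)=\sum_{0\leq m\leq n}\frac{R(X\sqcup Y)}{\zeta(X,Y)}\,,$$
where $X$ has degree $m$, $Y$ has degree $n-m$, and the ratio is expanded for $|X|\ll|Y|$. This is a formal sum of
components $\Delta_{m,k}(R)\in\CV_{m,k}\otimes\CV$, with $k$ bounded below, and $\Delta$ is coassociative. If $R$ has
degree $(n,d)$ and $\Delta_{m,k}(R)\neq0$, we call $(m,k)$ a \emph{left degree} and $(n-m,d-k)$ a \emph{right degree}
of $R$.

Write $\Delta(a)=\sum a'\otimes a''$ and $\Delta(b)=\sum b'\otimes b''$. Sorting the summands of $a*b$ by the way
they meet $X$ and $Y$, we get
\begin{equation}\label{eq:mackey}
  \Delta(a*b)=\sum\,(*\otimes*)\left(\frac{\zeta(a'',b')}{\zeta(b',a'')}\cdot a'\otimes b'\otimes a''\otimes b''\right).
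\end{equation}
Here $\zeta$ is evaluated on the variables of $a''$ and $b'$. If these have horizontal degrees $m''$ and $m'$, then
the ratio expands as $q^{(m'',m')}$ plus terms of positive degree in the variables of $b'$. Since each $\CS_n$ is a
$\Lambda_n$-module, \eqref{eq:mackey} shows that $\Delta_{m,k}(\CS)\subset\CS\otimes\CS$.

\begin{lemma}\label{lem:form}
There is a unique Hermitian form on $\CS$ for which distinct degrees are orthogonal,
$(1,1)=(e_{i,k},e_{i,k})=1$, and
\begin{equation}\label{eq:hopf}
  (R,a*b)=(\Delta(R),a\otimes b)\,.
\end{equation}
This form is non-degenerate.
\end{lemma}

\begin{proof}
We are forced to define $(R,e_{i_1,k_1}*\dots*e_{i_N,k_N})$ as the constant term of
$z_1^{-k_1}\cdots z_N^{-k_N}R/\zeta_\prec$, where $z_1\prec\dots\prec z_N$ and we expand for $|z_1|\ll\dots\ll|z_N|$.
These numbers determine $R$. Suppose that $R$ is also a product of generators. Then we obtain a sum over the
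color-preserving matchings of the two words. Each matching gives a second order $\prec'$ and second exponents
$k'_a$, and contributes the constant term of
  $$\prod_a z_a^{k_a'-k_a}\prod_{z\prec w,\ w\prec'z}\frac{\zeta(w,z)}{\zeta(z,w)}\,,$$
with each ratio expanded in $z/w$. The operation $\dagger$ exchanges the roles of the two words. Hence the pairing
of words is Hermitian, so it descends to $\CS$ in both arguments. Formula~\eqref{eq:hopf} is clear from the definition.
\end{proof}

\subsection{Slope subalgebras}
\

For $p\in\BR^I$, put $\phi_p(m,k)=k-p\cdot m$. Let $\CS_{\geq p}$ (respectively $\CS_{>p}$) be the span of the
homogeneous elements whose left degrees with $m\ne0$ all satisfy $\phi_p\geq0$ (respectively $\phi_p>0$). Let
$\CS_{\leq p}$ be the span of those whose right degrees all satisfy $\phi_p\leq0$. These are subalgebras,
by~\eqref{eq:mackey}. The left degrees $(\alpha_i,k)$ control the order of $R$ at $z_{i1}=0$, so the graded pieces of
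$\CS_{\geq p}$ are finite-dimensional.

\begin{definition}
The \underline{slope subalgebra} is $\CB_p=\CS_{\geq p}\cap\CS_{\leq p}$. Equivalently, it is the part of
$\CS_{\geq p}$ in the degrees $(n,d)$ with $d=p\cdot n$.
\end{definition}

We grade $\CB_p$ by the horizontal degree. Let $\Delta_p$ be the sum of the $\Delta_{m,k}$ with $k=p\cdot m$. By
coassociativity, it maps $\CB_p$ to $\CB_p\otimes\CB_p$. By~\eqref{eq:mackey}, it is a homomorphism for the product
  $$(a'\otimes a'')(b'\otimes b'')=q^{(\deg a'',\,\deg b')}\,a'b'\otimes a''b''\,.$$
Thus $\CB_p$ is a \emph{twisted bialgebra}, as in~\cite[Chapter 1]{Lu}.

An \emph{increasing path} is a map $\tau\mapsto p(\tau)\in\BR^I$ whose coordinates are increasing bijections of $\BR$.
The basic example is $p+\tau c$, for weights $c\in\BR^I_{>0}$.

\begin{proposition}\label{prop:factor}(cf.~\cite{N4,N6})
For any increasing path, multiplication gives isometric isomorphisms
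  $$\bigotimes^\rightarrow_{\tau\in\BR}\CB_{p(\tau)}\simeq\CS\,,\qquad
    \bigotimes^\rightarrow_{\tau\geq\tau_0}\CB_{p(\tau)}\simeq\CS_{\geq p(\tau_0)}\,,\qquad
    \bigotimes^\rightarrow_{\tau>\tau_0}\CB_{p(\tau)}\simeq\CS_{>p(\tau_0)}\,,$$
with the factors in increasing order of $\tau$. It also gives an isometric isomorphism
$\CS_{\leq p}\otimes\CS_{>p}\simeq\CS$. The form is non-degenerate on all these subalgebras.
\end{proposition}

\begin{proof}
Let $a\in\CS_{\leq p}$ have degree $(m,k)$, and let $b\in\CS_{>p}$ be homogeneous. A term of~\eqref{eq:mackey} has
left degree with $\phi_p\geq\phi_p(m,k)-\phi_p(\deg a'')+\phi_p(\deg b')$. Therefore:
\begin{itemize}[leftmargin=0.9cm]
\item[$(\star)$] every left degree $(m',k')$ of $a*b$ satisfies $\phi_p(m',k')\geq\phi_p(m,k)$, equality forces
$m'\leq m$, and $\Delta_{m,k}(a*b)=a\otimes b$.
\end{itemize}
Take a second such product $a_1*b_1$ and apply~\eqref{eq:hopf} and $(\star)$ in both arguments. We find that
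$(a*b,a_1*b_1)$ vanishes unless $\deg a=\deg a_1$, and that it always equals $(a,a_1)(b,b_1)$. By iteration, all
the maps in the statement preserve the forms. They are also injective: in a linear relation among products $a*b$,
choose $\deg a$ with $\phi_p$ minimal and then $|m|$ maximal, and apply $(\star)$.

For surjectivity, we use induction on $|n|$. The \emph{slope} of $(m,k)$, for $m\ne0$, is the number $\tau$ with
$p(\tau)\cdot m=k$. Let $R\neq0$ have degree $(n,d)$ with $n\neq 0$. Let $\tau$ be the least slope of its left degrees,
and let $(m,k)$ be a left degree of slope $\tau$ with $|m|$ maximal. By coassociativity,
  $$\Delta_{m,k}(R)=\sum a\otimes b\ \in\ \CB_{p(\tau)}\otimes\CS_{>p(\tau)}\,.$$
By induction, $\sum a*b$ is a combination of ordered products with slopes $\geq\tau$. By $(\star)$, subtracting it
from $R$ removes the left degree $(m,k)$. Any new left degree has either larger slope, or slope $\tau$ and smaller $m$.
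Only finitely many $(m,k)$ with $m\leq n$ have slope between $\tau$ and the slope of $(n,d)$, so the process reaches $0$.
Thus $R$ is a combination of ordered products with slopes $\geq\tau$, which gives all the surjectivity claims. The last
assertion now follows from Lemma~\ref{lem:form}.
\end{proof}


\section{Positivity of the pairing}\label{sec:positivity}

In this Section, we assume that:
\begin{equation}\label{eq:div}
  \text{for every arrow } i\to j, \text{ one of } d_i,d_j \text{ divides the other}.
\end{equation}
This holds in case (Q), and for all symmetric, finite and affine Cartan matrices.

\subsection{Strings}
\

The \emph{string} of color $i$, length $m$ and center $x$ is the set of variables of color $i$
  $$xq_i^{m-1},\ xq_i^{m-3},\ \dots,\ xq_i^{1-m}\,,$$
listed here from top to bottom. A \emph{configuration} is a sequence $\lambda=(s_1,\dots,s_l)$ of strings with
independent centers $x_1,\dots,x_l$. If $R\in\CV$ has the same horizontal degree as $\lambda$, let $R_\lambda$ be its
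specialization to these strings. It is a rational function of the centers.

Since $\omega_{ii}(q_i^{-2})=0$, the function $\zeta_\prec$ vanishes on $\lambda$ unless $\prec$ runs through each
string from top to bottom. This has the following consequence.

\begin{lemma}\label{lem:poles}
For $R\in\CS$, every pole in $(\BC^*)^l$ of $R_\lambda/\prod_{a<b}\eta(s_a,s_b)$ lies on a hypersurface $x_a=cx_b$
with $a<b$ and $|c|>1$.
\end{lemma}

\begin{proof}
Any pole lies on a hypersurface $x_a=cx_b$ with $a<b$ and $c\in t_hq^{\BZ}$, for some arrow $h$ from the color $i$ of
$s_a$ to the color $j$ of $s_b$. Fix such a hypersurface, with $c=t_hq^u$ and $u\leq0$. It is enough to treat a single
function $\zeta_\prec$ in place of $R$, where $\prec$ runs through each string from top to bottom. The factors $\omega$
have no pole on our hypersurface, because $t_h\ne1$ when $i=j$. Put $D=D_h$ and $t=t_h$. The only relevant factor of
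$\zeta_\prec/\eta(s_a,s_b)$ is
\begin{equation}\label{eq:ratio}
  \prod_{z\in s_a,\ w\in s_b,\ w\prec z}\frac{q^Dz-tw}{z-q^Dtw}\,.
\end{equation}
On the hypersurface, write $z=tx_bq^\gamma$ and $w=x_bq^{\gamma'}$. Then $\gamma$ runs over an interval $[u-g,u+g]$ in
steps of $2d_i$, and $\gamma'$ runs over an interval $[-g',g']$ in steps of $2d_j$. A denominator of~\eqref{eq:ratio}
vanishes when $\gamma-\gamma'=D$, and a numerator vanishes when $\gamma-\gamma'=-D$.

We may assume that there are pairs with $\gamma-\gamma'=D$. Among them, let $\gamma_{\min}$ be the least value of
$\gamma$ and $\gamma'_{\max}$ the greatest value of $\gamma'$. Put
  $$M=\gamma_{\min}-(u-g)\in2d_i\BN\,,\qquad M'=g'-\gamma'_{\max}\in2d_j\BN\,.$$
As $\gamma_{\min}\geq D-g'$ and $\gamma'_{\max}\leq u+g-D$, we get $M+M'\geq2D-2u\geq2D$. Hence we can write
$2D=\epsilon+\epsilon'$ with $\epsilon\in2d_i\BN$, $\epsilon'\in2d_j\BN$, $\epsilon\leq M$ and $\epsilon'\leq M'$.
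Indeed, by~\eqref{eq:div}, either $d_i$ divides $d_j$ and we take $\epsilon'=\min(M',2D)$, or $d_j$ divides $d_i$ and we
take $\epsilon=\min(M,2D)$.

The map $(\gamma,\gamma')\mapsto(\gamma-\epsilon,\gamma'+\epsilon')$ moves $z$ down its string and $w$ up its string,
so it preserves the condition $w\prec z$. It therefore injects the vanishing denominators of~\eqref{eq:ratio} into the
vanishing numerators.
\end{proof}

The factors $\omega$ telescope along strings. Let $s,s'$ have color $i$, lengths $m,m'$ and centers $x,x'$, and let $z$
have color $i$. Then
\begin{align}
  \frac1{\omega(s,z)}&=q_i^{2m}\,\frac{z-xq_i^{1-m}}{z-xq_i^{m+1}}\,,\label{eq:tele1}\\
  \frac1{\omega(s,s')\,\omega(s',s)}&=q_i^{2mm'}\,
  \frac{(x-q_i^{m-m'}x')(x-q_i^{m'-m}x')}{(x-q_i^{m+m'}x')(x-q_i^{-m-m'}x')}\,.\label{eq:tele2}
\end{align}

\subsection{The Plancherel formula}
\

Define constants $\kappa_{i,m}$ by $\kappa_{i,1}=1$ and
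\begin{equation}\label{eq:kappa}
  \kappa_{i,m+1}=\kappa_{i,m}\cdot\frac{q_i^{2m}-1}{\prod_{k=1}^m\zeta_{ii}(q_i^{2k})\,\eta_{ii}(q_i^{-2k})}\,.
\end{equation}
They are positive, since $q>1$ and since the factors of $\eta_{ii}$ for $h$ and $\bar h$ take nonzero complex conjugate
values on $\BR_{>0}$. We abbreviate
  $$\int_\lambda F=\sum_{l\geq0}\frac1{l!}\sum_{(i_1,m_1),\dots,(i_l,m_l)}\ \prod_{a=1}^l\kappa_{i_a,m_a}
    \int_{|x_1|=\dots=|x_l|=1}F\,.$$
The sum is over the colors and lengths of the configurations $\lambda$ of the appropriate degree. All circles carry
their Haar measure of mass $1$.

\begin{theorem}\label{thm:plancherel}
Assume~\eqref{eq:div}. For all $R,R'\in\CS_n$, we have
\begin{equation}\label{eq:plancherel}
  (R,R')=\int_\lambda\frac{R_\lambda\,\overline{R'_\lambda}}{\prod_{a<b}|\zeta(s_a,s_b)|^2}\,.
\end{equation}
In particular, the Hermitian form on $\CS$ is positive definite.
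\end{theorem}

\begin{proof}
Denote the right-hand side by $\langle R,R'\rangle$. The map $z\mapsto1/\bar z$ preserves any string whose center has
modulus $1$. So the integrand is the restriction of the rational function
$R_\lambda(R'^\dagger)_\lambda/\prod_{a\neq b}\zeta(s_a,s_b)$. It is regular on the unit torus, by Lemma~\ref{lem:poles}
and~\eqref{eq:tele2}. By induction on $|n|$ and~\eqref{eq:hopf}, it suffices to prove that
\begin{equation}\label{eq:adjoint}
  \langle R,P*e_{i,k}\rangle=\langle\partial R,P\rangle\,,\qquad\text{where}\quad
  (\partial R)(X)=\int_{|z|\gg|X|}\frac{z^{-k}R(X\sqcup z)}{\zeta(X,z)}\,,
\end{equation}
for all $P\in\CS_{n-\alpha_i}$. Here $z$ has color $i$, and $\partial R\in\CS$ as it is a coefficient of $\Delta(R)$.

Let $m\geq0$, and let $s$ be a string of color $i$, length $m$ and center $x$ (empty if $m=0$). Put $z=xq_i^{m+1}$. Then
$s^+=s\sqcup z$ is a string with top $z$ and center $xq_i$. For a configuration $\lambda$ of degree $n-(m+1)\alpha_i$, set
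  $$F_m=\frac{z^{-k}\,R_{(\lambda,s^+)}\,(P^\dagger)_{(s,\lambda)}}
    {\zeta(\lambda,s^+)\,\zeta(s,\lambda)\prod_{a\ne b}\zeta(s_a,s_b)}\,.$$

\noindent
\emph{Step 1: $F_m$ is regular when all $|x_a|=1$ and $q_i^{-1}\leq|x|\leq1$.}
Apply Lemma~\ref{lem:poles} to $R$ and $(s_1,\dots,s_l,s^+)$, and to $P^\dagger$ and $(s,s_l,\dots,s_1)$. In both
sequences the moduli of the centers weakly increase, so no pole meets our region. This accounts for all the factors
$\eta$. The factors $\omega$ inside $\lambda$ are regular by~\eqref{eq:tele2}. For a string $s'\in\lambda$ of color $i$,
formulas~\eqref{eq:tele1} and~\eqref{eq:tele2} give
  $$\frac1{\omega(s',s^+)\,\omega(s,s')}=\mathrm{const}\cdot\frac{x-q_i^{m-m'}x'}{x-q_i^{m+m'}x'}\,,$$
which is regular for $|x|\leq|x'|$.

\medskip
\noindent
\emph{Step 2: the left-hand side of~\eqref{eq:adjoint}.}
We have $(P*e_{i,k})^\dagger=e_{i,-k}*P^\dagger$. On a configuration, a summand of this product vanishes unless the
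variable of $e_{i,-k}$ is the top of a string $s^+$. Separating that string from the others, we get
\begin{equation}\label{eq:lhs}
  \langle R,P*e_{i,k}\rangle=\sum_{m\geq0}\kappa_{i,m+1}\,\zeta(z,s)\int_\lambda\int_{|x|=q_i^{-1}}F_m\,.
\end{equation}
Here $\zeta(z,s)$ is a constant, and the $l+1$ possible positions of $s^+$ turn $1/(l+1)!$ into $1/l!$.

\medskip
\noindent
\emph{Step 3: the right-hand side of~\eqref{eq:adjoint}.}
Specialize $X$ to strings with generic centers on the unit circle, and shrink the contour of $z$ to $|z|=1$. By
Lemma~\ref{lem:poles}, with $z$ as the last string, $R(X\sqcup z)/\eta(X,z)$ has no poles on the way. By~\eqref{eq:tele1},
we cross one simple pole $z=xq_i^{m+1}$ for each string $s$ of color $i$. The residue of $\frac{dz}{z\,\omega(s,z)}$ there
is $q_i^{2m}-1$. Hence
\begin{equation}\label{eq:rhs}
  \langle\partial R,P\rangle=\int_\lambda\int_{|x|=q_i^{-1}}F_0\ +\
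  \sum_{m\geq1}\kappa_{i,m}\,\frac{q_i^{2m}-1}{\eta(s,z)}\int_\lambda\int_{|x|=1}F_m\,.
\end{equation}
The expressions~\eqref{eq:lhs} and~\eqref{eq:rhs} agree by Step 1 and~\eqref{eq:kappa}, which
proves~\eqref{eq:plancherel}.

For $R=R'\ne0$, all terms of~\eqref{eq:plancherel} are non-negative, and those in which every string has length $1$ are
positive.
\end{proof}


\section{Multiplicities and Weyl groups}\label{sec:weyl}

In this Section, we drop the assumption~\eqref{eq:div}. We keep track of signatures as well as dimensions, in order to
transport Theorem~\ref{thm:plancherel} to all isotropic rays.

\subsection{Characters and signatures}
\

For a graded space $M$ with finite-dimensional pieces, let $\ch M=\sum\dim M_{n,d}\,y^nv^d$. If $M$ carries a Hermitian
form, define $\sg M$ in the same way, with the signature (positive minus negative index) in place of the dimension. Both
series are multiplicative under tensor products. We write
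  $$\Exp\Big(\sum a_{n,d}\,y^nv^d\Big)=\prod(1-y^nv^d)^{-a_{n,d}}\,.$$
A power series in $y$ over $\BZ((v))$ with constant term $1$ has a unique expression of this form, with $n\ne0$ and
$a_{n,d}\in\BZ$.

\begin{lemma}\label{lem:mult}
There are integers $a_{n,d}$ and $a'_{n,d}$, independent of $p$, such that
  $$\ch\CB_p=\Exp\Big(\sum_{p\cdot n=d}a_{n,d}\,y^nv^d\Big),\qquad
    \sg\CB_p=\Exp\Big(\sum_{p\cdot n=d}a'_{n,d}\,y^nv^d\Big)$$
for all $p\in\BR^I$. Moreover, $a_{n,d+|n|}=a_{n,d}$.
\end{lemma}

\begin{proof}
Suppose that $p'\cdot n=p''\cdot n=d$, and choose $p$ smaller than $p'$ and $p''$ in every coordinate. Apply
Proposition~\ref{prop:factor} to the line through $p$ and $p'$. It shows that $y^nv^d$ has the same exponent in
$\ch\CB_{p'}$ as in $\ch\CS_{\geq p}$. The same holds for $p''$, and for signatures. For the last claim, multiplication
by the product of all variables identifies $\CB_p$ with $\CB_{p+(1,\dots,1)}$.
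\end{proof}

We set $a_{n,d}=a'_{n,d}=0$ for $n\notin\BN^I$.

\subsection{Reflections}
\

Fix a real vertex $i$ and a point $p$ with $p_i=0$, so that $e=e_{i,0}\in\CB_p$. Let $\partial_L$ and $\partial_R$ be the
operators on $\CB_p$ adjoint to left and right multiplication by $e$. They commute, and they are the coefficients of
$e\otimes-$ and $-\otimes e$ in $\Delta_p$. Hence
  $$\partial_L(ab)=\partial_L(a)b+q^{(\alpha_i,\deg a)}a\,\partial_L(b),\qquad
    \partial_R(ab)=a\,\partial_R(b)+q^{(\alpha_i,\deg b)}\partial_R(a)b\,.$$
Let $\CK=\ker\partial_R$. The next proof uses interpolation along strings, as in~\cite{TV}.

\begin{lemma}\label{lem:bounded}
We have $\CK_n=0$ if $d_in_i>-\sum_{j\ne i}(\alpha_i,\alpha_j)n_j$.
\end{lemma}

\begin{proof}
Let $R\in\CK_n$ have numerator $r$. Index by $\nu=1,\dots,N$ the pairs $(h,w)$, where $h\colon i\to j$ is in $H$ and $w$
is a variable of color $j$. Put $u_\nu=q^{D_h}t_hw$. The $u_\nu$ lie in distinct cosets of $q^\BZ$. As a function of
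$z_{i1}$, the element $R$ is regular at $0$ because $R\in\CS_{\geq p}$, and it vanishes at $\infty$ because
$R\in\CS_{\leq p}\cap\CK$. So $r$ is a polynomial of degree $<N$ in each variable of color $i$.

Specialize the variables of color $i$ to a union of strings with tops $u_1,\dots,u_N$ and any lengths $k_\nu\geq0$ adding
up to $n_i$. By our assumption, $k_\nu>D_h/d_i$ for some $\nu=(h,w)$. This string contains both $z'=q^{D_h}t_hw$ and
$z''=q^{-D_h}t_hw$. For $\CD_n\zeta_\prec$ to be nonzero there, we would need $w\prec z'\prec z''\prec w$. Hence $r$
vanishes at all these specializations.

A symmetric polynomial of degree $<N$ in each variable with this vanishing property is zero, by induction on the number
of variables. Indeed, setting the last variable equal to $u_\nu$ gives a polynomial with the same property, with $u_\nu$
replaced by $q_i^{-2}u_\nu$. Thus $r$ has $N$ distinct roots in the last variable.
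\end{proof}

\begin{proposition}\label{prop:weyl}
If $i$ is real and $n\in\BN^I\setminus\BN\alpha_i$, then $a_{n,d}=a_{s_i(n),d}$ and $a'_{n,d}=a'_{s_i(n),d}$.
\end{proposition}

\begin{proof}
Choose $p$ with $p_i=0$ and $p\cdot n=d$. Write $(k)_t=1+t+\dots+t^{k-1}$. The operator $\partial_R$ is locally nilpotent
and satisfies $\partial_R(ae)=a+q_i^2\partial_R(a)e$. As in~\cite[Lemma 16.1.2]{Lu}, this gives
$\CB_p=\bigoplus_k\CK e^k$. Since $\partial_R(ae^k)=(k)_{q_i^2}\,ae^{k-1}$ for $a\in\CK$, the sum is orthogonal, and the
form on $\CK e^k$ is a positive multiple of the form on $\CK$. Thus
  $$\ch\CB_p=\frac{\ch\CK}{1-y^{\alpha_i}}\,,\qquad\sg\CB_p=\frac{\sg\CK}{1-y^{\alpha_i}}\,.$$
It remains to show that $\ch\CK$ and $\sg\CK$ are $s_i$-invariant, for then so are their exponents.

The operator $E(a)=ea-q^{(\alpha_i,\deg a)}ae$ preserves $\CK$, and it is adjoint to $\partial_L$ on $\CK$. The Leibniz
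rule gives
  $$\partial_LE(a)-q_i^2E\partial_L(a)=\big(1-q^{2(\alpha_i,\deg a)}\big)a\,.$$
So $E$ and $F(a)=q_i^2q^{-(\alpha_i,\deg a)}\partial_L(a)/(q_i-q_i^{-1})$ make $\CK$ a
$U_{q_i}(\mathfrak{sl}_2)$-module, in which $\CK_m$ has weight $(m,\alpha_i)/d_i$. By Lemma~\ref{lem:bounded}, it is a
direct sum of finite-dimensional modules.

Let $\CK^\circ_m=\CK_m\cap\ker\partial_L$, and let $-N$ be its weight. Then $\CK$ is the direct sum of the spaces
$E^k\CK_m^\circ$ with $0\leq k\leq N$. For $a\in\CK_m^\circ$, we have
  $$\partial_LE^k(a)=(k)_{q_i^2}\big(1-q_i^{2(k-1-N)}\big)E^{k-1}(a)\,,$$
and the scalar is positive for $1\leq k\leq N$. So these spaces are mutually orthogonal, and each $E^k\CK_m^\circ$ has the
dimension and the signature of $\CK_m^\circ$. As $s_i$ exchanges the degrees of $E^k\CK_m^\circ$ and
$E^{N-k}\CK^\circ_m$, the claim follows.
\end{proof}

We call $n\in\BN^I\setminus0$ \emph{imaginary} if every element of the orbit $Wn$ lies in $\BN^I$ and has connected
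support. An element $n'$ of minimal height in such an orbit satisfies $(n',\alpha_i)\leq0$ for all $i\in I$. We shall also
use the following fact:
\begin{itemize}[leftmargin=1cm]
\item[$(\star\star)$] Suppose that $n\in\BN^I\setminus0$ has connected support $J$, and $(n,\alpha_j)=0$ for all $j\in J$.
Then $J$ satisfies~\eqref{eq:div}, and $J$ determines $n$ up to a scalar.
\end{itemize}
Indeed, if some $j\in J$ carries a loop, then $(n,\alpha_j)=0$ forces $J=\{j\}$. Otherwise $J$ is of affine type, by
\cite[Theorem 4.3]{K}.

\begin{corollary}\label{cor:roots}
Let $n\in\BN^I\setminus0$ and $d\in\BZ$.

\noindent
(a) If $(n,n)>0$, then $a_{n,d}=1$ if $n$ is a real root, and $a_{n,d}=0$ otherwise.

\noindent
(b) If $(n,n)\leq0$ and one of $a_{n,d},a'_{n,d}$ is nonzero, then $n$ is imaginary.

\noindent
(c) If $(n,n)=0$, then $a'_{n,d}=a_{n,d}$.
\end{corollary}

\begin{proof}
(a) There is a vertex $i$ with $(n,\alpha_i)>0$, and it must be real. If $n\notin\BN\alpha_i$, we use
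Proposition~\ref{prop:weyl} and induction on $|n|$. For multiples of $\alpha_i$, note that $e_{i,0}^k$ is a nonzero
constant, so $\CS_{k\alpha_i}=\Lambda_{k\alpha_i}$. In these degrees $\CS_{\geq0}$ consists of all symmetric polynomials,
and has character $\Exp(y^{\alpha_i}/(1-v))$. So $a_{k\alpha_i,d}=\delta_{k1}$ for $d\geq0$, and hence for all $d$.

(b) No element of $Wn$ is a multiple of a real root, so Proposition~\ref{prop:weyl} applies along the whole orbit. Thus
$Wn\subset\BN^I$. If no arrow joins two disjoint subsets $J',J''\subset I$, then the algebra $\CS_{\geq p}$ for
$J'\sqcup J''$ is, isometrically, the tensor product of those for $J'$ and $J''$. So both exponents vanish in all degrees
with disconnected support.

(c) By (b), we may assume that $n$ is imaginary and of minimal height in its orbit. Then $(n,n)=0$ puts us in the situation
of $(\star\star)$. We may replace $I$ by the support of $n$, and there $\sg=\ch$ by Theorem~\ref{thm:plancherel}.
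\end{proof}


\section{Quantum Borcherds algebras and PBW bases}\label{sec:borcherds}

We now show that the primitive elements of $\CB_p$ satisfy the Serre relations, and deduce from this that they generate
$\CB_p$ with no further relations.

\subsection{Borcherds data}
\

A \emph{Borcherds datum} is a family $\{\beta_\nu\}$ in $\BN^I\setminus0$, taking each value finitely many times, such
that for $\nu\ne\mu$:
  $$(\beta_\nu,\beta_\mu)\leq0\,,\qquad\text{and}\qquad
    c_{\nu\mu}=\frac{2(\beta_\nu,\beta_\mu)}{(\beta_\nu,\beta_\nu)}\in\BZ\quad\text{if }(\beta_\nu,\beta_\nu)>0\,.$$
Write $[a,b]_q=ab-q^{(\deg a,\deg b)}ba$ and $\mathrm{ad}_q(a)=[a,-]_q$. The algebra $U_q(\fn)$ is generated by elements
$b_\nu$ of degree $\beta_\nu$, subject to the following relations for $\nu\neq\mu$:
\begin{equation}\label{eq:serre}
\begin{split}
  \mathrm{ad}_q(b_\nu)^{1-c_{\nu\mu}}(b_\mu)=0&\qquad\text{if }(\beta_\nu,\beta_\nu)>0\,,\\
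  b_\nu b_\mu-b_\mu b_\nu=0&\qquad\text{if }(\beta_\nu,\beta_\mu)=0\,.
\end{split}
\end{equation}
It is a twisted bialgebra in which the $b_\nu$ are primitive. The same relations at $q=1$ define the Lie algebra $\fn$,
the positive part of a Borcherds algebra~\cite{Bo1}. We shall use the quantum Gabber-Kac theorem:

\begin{theorem}\label{thm:gk}(\cite{Ka,KT,SVdB})
For transcendental $q$, the form on $U_q(\fn)$ determined by~\eqref{eq:hopf} and $(b_\nu,b_\mu)=\delta_{\nu\mu}$ is
non-degenerate. Moreover, $U_q(\fn)$ and $U(\fn)$ have the same graded dimensions.
\end{theorem}

\subsection{Primitive elements}
\

Fix $p\in\BR^I$. An element $b\in\CB_p$ is \emph{primitive} if $\Delta_p(b)=b\otimes1+1\otimes b$. We call $p'\in\BR^I$
\emph{generic for $n$} if $p'\cdot n=p\cdot n$ and $p'\cdot m\notin\BZ$ for all $m\in\BZ^I\setminus\BQ n$. Such points are
dense in the hyperplane $p'\cdot n=p\cdot n$, and for them $\CB_{p'}$ lives on the ray through $n$.

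Let $R\in\CB_p$ have degree $n$. If $p'$ is close enough to $p$, then every left degree of $R$ with $\phi_p>0$ also has
$\phi_{p'}>0$, since only finitely many $m\leq n$ occur. This gives two ways to pass to a single ray:
\begin{itemize}[leftmargin=1cm]
\item[(P1)] If $R$ is primitive, then it is a primitive element of $\CB_{p'}$ for every $p'$ that is generic for $n$ and
close to $p$.
\item[(P2)] Suppose that the left factors of $\Delta_p(R)$ have degrees in $\{n\}\cup\BN\beta$, where $\beta\notin\BQ n$.
Then $R\in\CB_{p'}$ for every $p'$ that is generic for $n$, close to $p$, and satisfies $p'\cdot\beta<p\cdot\beta$.
\end{itemize}

\begin{proposition}\label{prop:serre}
Let $b,b'\in\CB_p$ be linearly independent primitive elements of degrees $\beta,\beta'$.

\noindent
(a) If $(\beta,\beta)>0$, then $\beta$ is a real root and $\beta'\notin\BQ\beta$. Otherwise, $\beta$ is imaginary.

\noindent
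(b) We have $(\beta,\beta')\leq0$.

\noindent
(c) The elements $b,b'$ satisfy the relations~\eqref{eq:serre}.
\end{proposition}

\begin{proof}
(a) By (P1), $b$ is a primitive element of some $\CB_{p'}$ living on the ray through $\beta$. So $a_{m,k}\neq0$ for some $m$
on that ray. If $(\beta,\beta)\leq0$, then $\beta$ is imaginary by Corollary~\ref{cor:roots}(b). Otherwise, by
Corollary~\ref{cor:roots}(a), the ray contains a real root $\alpha$, and $\CB_{p'}$ is one-dimensional in each degree
$k\alpha$. Let $b_1$ span degree $\alpha$. The coproduct of $b_1^k$ has the component
$(k)_{q^{(\alpha,\alpha)}}\,b_1\otimes b_1^{k-1}$, so $b_1^k$ is nonzero, and it is not primitive for $k\geq2$. Hence
$\beta=\alpha$. If $\beta'$ were on the same ray, we could use one point $p'$ for both $b$ and $b'$, and they would be
proportional.

(b) If $\beta,\beta'$ are both imaginary, choose $w\in W$ with $|w\beta|$ minimal. Then
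$(\beta,\beta')=(w\beta,w\beta')\leq0$. So assume that $\beta$ is a real root. Put $Q=q^{(\beta,\beta)}$ and
$u_k=\mathrm{ad}_q(b)^k(b')$. Induction on $k$ gives the standard formula
\begin{equation}\label{eq:ad}
  \Delta_p(u_k)=u_k\otimes1+\sum_{j=0}^k\binom kj_Q\ \prod_{l=k-j}^{k-1}\Big(1-Q^lq^{2(\beta,\beta')}\Big)\cdot
  b^j\otimes u_{k-j}\,,
\end{equation}
where the Gaussian binomials are built from the numbers $(k)_Q$. Suppose that $(\beta,\beta')>0$. Then the term $j=1$ shows
inductively that $u_k\neq0$ for all $k$. For large $k$, the vector $\beta'+k\beta$ has positive norm, so it is a multiple of
a real root, by (P2) and Corollary~\ref{cor:roots}(a). The greatest common divisor of its coordinates is bounded, because
$\beta'\notin\BQ\beta$. Real roots have bounded norm, so the norm of $\beta'+k\beta$ is bounded as $k\to\infty$. This is a
contradiction.

(c) Let $\beta$ be a real root. Then $N=-2(\beta,\beta')/(\beta,\beta)$ lies in $\BN$, and $u_{N+1}$ is primitive
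by~\eqref{eq:ad}. Its degree differs from $\beta$ and pairs positively with $\beta$. So $u_{N+1}=0$ by (b).

It remains to treat imaginary $\beta,\beta'$ with $(\beta,\beta')=0$. The commutator $[b,b']$ is primitive. Suppose that it
is nonzero. Then $\beta+\beta'$ is imaginary, by the proof of (a). Choose $w\in W$ that minimizes first $|w\beta|$ and then
$|w\beta'|$. Let $n=w\beta$ and $n'=w\beta'$ have supports $J$ and $J'$.

We have $(n,\alpha_i)\leq0$ for all $i$, so $(n,n')=0$ forces $(n,\alpha_i)=0$ for $i\in J'$. Thus the reflections in the real
vertices of $J'$ fix $n$, and our choice of $w$ gives $(n',\alpha_i)\leq0$ for all $i$. In turn, $(n',\alpha_i)=0$ for
$i\in J$. It follows that no vertex of $J'\setminus J$ is adjacent to $J$, and no vertex of $J\setminus J'$ is adjacent to
$J'$. Since the support $J\cup J'$ of $n+n'$ is connected, we get $J=J'$. By $(\star\star)$, the vectors $\beta$ and $\beta'$
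are proportional, hence isotropic.

By (P1), both $b$ and $b'$ are primitive in some $\CB_{p'}$ living on this isotropic ray. By Corollary~\ref{cor:roots}(c), we
have $\sg\CB_{p'}=\ch\CB_{p'}$, so the form on $\CB_{p'}$ is positive definite. But the primitive element $[b,b']$ is
orthogonal to $bb'$ and $b'b$ by~\eqref{eq:hopf}, and hence to itself. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\

For $n\neq0$, let $P_n\subset\CB_{p,n}$ be the space of primitive elements. Let $C_n\subset\CB_{p,n}$ be the span of the
products of two elements of nonzero degree. The form on $\CB_p$ is non-degenerate, so $P_n=C_n^\perp$ by~\eqref{eq:hopf}. We
prove by induction on $|n|$ that $\CB_{p,n}=P_n\oplus C_n$.

Assume this for $|n|<N$. The form is then non-degenerate on these $P_n$, and we choose orthogonal bases $\{b_\nu\}$ of them
with norms $\pm1$. By Proposition~\ref{prop:serre}, their degrees form a Borcherds datum, and there is a homomorphism of
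twisted bialgebras $U_q(\fn)\to\CB_p$. The pullback of our form satisfies~\eqref{eq:hopf}. So it is the form of
Theorem~\ref{thm:gk}, extended sesquilinearly from $\BR$ and multiplied by a sign in each multidegree in the $b_\nu$.
Therefore the homomorphism is injective, and the form is non-degenerate on its image. By induction, the image contains
$\CB_{p,n}$ for $|n|<N$, and so it equals $C_n$ in the degrees with $|n|=N$. This gives $\CB_{p,n}=C_n^\perp\oplus C_n$ for
$|n|=N$.

Letting $N\to\infty$, we obtain a Borcherds datum and an isomorphism $U_q(\fn_p)\simeq\CB_p$. Any other homogeneous basis of
$\bigoplus_nP_n$ also satisfies~\eqref{eq:serre} and generates $\CB_p$. It therefore gives an isomorphism too, by comparing
dimensions.

Finally, Theorem~\ref{thm:gk} and Lemma~\ref{lem:mult} give
\begin{equation}\label{eq:dim}
  \dim\fn_{p,n}=a_{n,\,p\cdot n}\qquad\text{whenever } p\cdot n\in\BZ\,.
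\end{equation}
The real roots of a Borcherds algebra are its roots of positive norm. By Corollary~\ref{cor:roots}(a), taking degrees
identifies them with the real roots $\alpha$ such that $p\cdot\alpha\in\BZ$, compatibly with signs and reflections. On both
sides, a positive real root is simple if and only if its reflection permutes the other positive real roots. This completes
the proof. \qed

\begin{remark}
The spaces $\CB_p$ and $P_n$ are cut out by linear equations over the field generated by $q$ and the $t_h$. Hence the
presentation~\eqref{eq:serre} holds over that field. In particular, Theorem~\ref{thm:main} holds over the fields of rational
functions $\BQ(q)$ and $\BQ(q,t_h)$ used in the literature.
\end{remark}

\subsection{PBW bases}
\

Fix an increasing path $p(\tau)$. Let $\CI_\tau$ be an orthogonal homogeneous basis of the primitive elements of
$\CB_{p(\tau)}$, with any total order. We order the alphabet $\CI=\bigsqcup_\tau\CI_\tau$ so that letters with larger $\tau$
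are smaller, in agreement with~\cite{KKMT}.

Write a Lyndon word $\ell$ of length $>1$ as $\ell'\ell''$, where $\ell''$ is its longest proper Lyndon suffix. Set
$e_\ell=[e_{\ell'},e_{\ell''}]_q$, starting from $e_b=b$ for $b\in\CI$. We call $\ell$ \emph{standard} if its letters lie in one
$\CI_\tau$ and it is standard for the Lie algebra $\fn_{p(\tau)}$ in the sense of~\cite{LR}. This means that its Lie bracketing
is not a combination of the bracketings of larger Lyndon words of the same degree.

The path is called \emph{generic} if each lattice $\{n\in\BZ^I\,|\,p(\tau)\cdot n\in\BZ\}$ has rank $\leq1$. For any weights
$c$, the line $p+\tau c$ is generic for all $p$ outside countably many hyperplanes.

\begin{theorem}\label{thm:pbw}
For any weighted quiver and any increasing path, we have
  $$\CS\ =\bigoplus^{k\in\BN}_{\ell_1\geq\dots\geq\ell_k\ \mathrm{standard\ Lyndon\ words}}\BC\cdot e_{\ell_1}\dots e_{\ell_k}\,.$$
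There are $a_{n,d}$ standard Lyndon words of degree $(n,d)$. Suppose that the path is generic, and that $\CB_{p(\tau)}\neq\BC$
lives on the ray through $n$. Then:

\noindent
(a) if $(n,n)>0$, the algebra $\CB_{p(\tau)}$ is a polynomial ring in one variable, whose degree is a real root;

\noindent
(b) if $(n,n)=0$, it is the polynomial ring on $\CI_\tau$;

\noindent
(c) if $(n,n)<0$, it is the free associative algebra on $\CI_\tau$, and every Lyndon word in $\CI_\tau$ is standard.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:factor} and Theorem~\ref{thm:main}, it suffices to treat a single factor $U_q(\fn_{p(\tau)})$.
Consider the algebra with the presentation~\eqref{eq:serre} over the local ring $\BQ[q]_{(q-1)}$. Its fiber at $q=1$ is the
rational form of $U(\fn_{p(\tau)})$, where our monomials form a basis by~\cite{LR} and the classical PBW theorem. By Nakayama's
lemma, they span $U_q(\fn_{p(\tau)})$ in each degree. They are a basis by the equality of dimensions in Theorem~\ref{thm:gk}.
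The number of words is given by~\eqref{eq:dim}. Parts (a)--(c) are read off from~\eqref{eq:serre}.
\end{proof}

\begin{corollary}\label{cor:affine}
Suppose that the Cartan matrix is of affine type, twisted or not, with null root $\delta$.

\noindent
(a) Every $\CB_p$ is the tensor product of the positive half of the quantum group attached to the real roots $\alpha$ with
$p\cdot\alpha\in\BZ$, and of a polynomial ring whose generators have degrees in $\BN\delta$.

\noindent
(b) For a generic path, the monomials $\prod_{b\in\CI}b^{k_b}$, taken in decreasing order, form an orthogonal basis of $\CS$. If
all the letters are scaled to have norm $1$, then the canonical tensor of the form is the ordered product
  $$\prod_{b\in\CI}\ \sum_{k\geq0}\frac{b^k\otimes b^k}{(1)_{Q_b}(2)_{Q_b}\cdots(k)_{Q_b}}\,,\qquad Q_b=q^{(\deg b,\,\deg b)}\,.$$
\end{corollary}

\begin{proof}
Imaginary degrees are multiples of $\delta$, and so are orthogonal to all degrees. The corresponding generators are therefore
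central in $\CB_p$, which gives (a). For (b), only cases (a) and (b) of Theorem~\ref{thm:pbw} occur, and the letters have
positive norm by Theorem~\ref{thm:plancherel}. In a polynomial ring on orthonormal primitive generators, \eqref{eq:hopf} shows
that distinct monomials are orthogonal, and that $\prod_bb^{k_b}$ pairs with itself to $\prod_b(1)_{Q_b}\cdots(k_b)_{Q_b}$. Now
apply Proposition~\ref{prop:factor}.
\end{proof}


\section{Quivers and Kac polynomials}\label{sec:quivers}

In this Section, we are in case (Q). Let $A_n$ be the Kac polynomial of the quiver, which counts the absolutely indecomposable
representations of dimension $n$ over finite fields. We shall deduce Theorem~\ref{thm:quiver} from the following count.

\begin{proposition}\label{prop:kac}
We have $a_{n,d}=A_n(1)$ for all $n\in\BN^I\setminus0$ and $d\in\BZ$.
\end{proposition}

\subsection{A coideal subalgebra}
\

Let $\CA\subset\CS$ consist of those $R$ such that, for every configuration $\lambda$, the function $R_\lambda$ has no pole along
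any hyperplane $x_a=0$. In terms of the numerator $r$, this says that $r_\lambda$ is a polynomial divisible by
$x^{\deg\CD_{m\alpha_i}}$ for each string of color $i$, length $m$ and center $x$. Taking all lengths equal to $1$, we see that
$r$ is a polynomial. So the pieces $\CA_{n,d}$ are finite-dimensional, and they vanish for $d\ll0$.

\begin{lemma}\label{lem:coideal}
The series $\ch\CA/\ch\CS_{>0}$ has coefficients in $\BZ[v,v^{-1}]$.
\end{lemma}

\begin{proof}
We first note three properties of $\CA$.
\begin{itemize}[leftmargin=0.7cm]
\item It is a subalgebra. Indeed, a nonzero summand of $(a*b)_\lambda$ gives an upper part of each string to $a$ and the
remaining lower part to $b$, and each $\zeta_{ij}$ is regular at $0$ and $\infty$.
\item It contains $\CS_{>0}$. Indeed, the condition on the left degrees $(m\alpha_i,k)$ implies that every monomial of $r$ has
degree $\geq\deg\CD_{m\alpha_i}$ in $z_{i1},\dots,z_{im}$.
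\item We have $\Delta_{m,k}(\CA)\subset\CA\otimes\CS$. To see this, regard the variables $Y$ in the definition of $\Delta$ as
strings of length $1$. The expansion only multiplies $r$ by functions that are polynomial in $X$.
\end{itemize}

By Proposition~\ref{prop:factor}, we have $\CS\simeq\CS_{\leq0}\otimes\CS_{>0}$. Let $\pi\colon\CS\to\CS_{\leq0}$ be the orthogonal
projection, which is induced by the augmentation of $\CS_{>0}$. Put $M=\pi(\CA)$. The vertical degrees of $M_n$ are $\leq0$ and
bounded below, so $M_n$ is finite-dimensional. We claim that $\ch\CA=\ch M\cdot\ch\CS_{>0}$.

Let $\{b_k\}$ and $\{b^k\}$ be dual homogeneous bases of $\CS_{>0}$, and write $R\in\CA$ as $\sum a_k*b_k$ with
$a_k\in\CS_{\leq0}$. Let $R_k\in\CA$ be obtained by pairing the right factor of $\Delta(R)$ with $b^k$. For $a\in\CS_{\leq0}$, we have
$(a_k,a)=(R,a*b^k)=(R_k,a)$. So $a_k=\pi(R_k)$, and $\CA\subset M*\CS_{>0}$.

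Conversely, lift a homogeneous basis $\{f\}$ of $M$ to elements $\tilde f\in\CA$. The product $\tilde f*b_k\in\CA$ equals $f*b_k$
plus terms whose factor in $\CS_{>0}$ has larger horizontal degree. So these products are linearly independent, and the claim
follows.
\end{proof}

\subsection{The character of $\CA$}
\

We use the filtration by specializations of~\cite{FHHSY}, cf.~\cite{MW,JN1}. For $m\in\BN^I$ and a polynomial $g\in\Lambda_m$, put
  $$G_{m,g}=\frac g{\CD_m}\prod_{i\in I}\prod_{a\neq b}(z_{ia}-q^{-2}z_{ib})\,.$$

\begin{lemma}
We have $G_{m,g}\in\CA$.
\end{lemma}

\begin{proof}
Up to a nonzero scalar, $\zeta_\prec=\omega_\prec N_\prec/\CD_m$. Here $\omega_\prec$ collects the factors $\omega$, and $N_\prec$ is
a product of linear forms $z-qt_hw$ with $z\prec w$. At any point of the torus, we have $N_\prec\neq0$ when $\prec$ lists the
variables by increasing modulus. By the Nullstellensatz, the $N_\prec$ generate the unit ideal in the ring of all Laurent
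polynomials. Since $\CD_mG_{m,g}/\omega_\prec$ is a polynomial for every $\prec$, we get $G_{m,g}=\sum_\prec f_\prec\zeta_\prec$ with
Laurent polynomials $f_\prec$. Symmetrizing shows that $G_{m,g}\in\CS$. Its numerator is a polynomial which vanishes on all strings
of length $\geq2$, so it lies in $\CA$.
\end{proof}

The \emph{type} of a configuration $\lambda$ is the sequence $n^1\geq n^2\geq\cdots$ in $\BN^I$, where $n^k_i$ is the number of
strings of color $i$ and length $\geq k$. Let $1-\rho_i$ be the number of loops of $\Omega$ at $i$, and put
$(v;v)_m=\prod_{i\in I}\prod_{j=1}^{m_i}(1-v^j)$.

\begin{lemma}\label{lem:gordon}
We have
  $$\ch\CA=\sum_{n^1\geq n^2\geq\cdots}\ \prod_{k\geq1}\frac{y^{n^k}\,v^{\frac12(n^k,n^k)-\rho\cdot n^k}}{(v;v)_{n^k-n^{k+1}}}\,.$$
\end{lemma}

\begin{proof}
Fix $n$, and choose one configuration of each type of degree $n$. Order them totally, so that the sum of the squares of the lengths
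weakly increases. Put
  $$\CA^\lambda=\{R\in\CA_n\,|\,R_\mu=0\text{ for all }\mu>\lambda\}\,.$$
Specialization to strings of length $1$ is injective. So $\ch\CA_n$ is the sum over $\lambda$ of the characters of the spaces
$\{R_\lambda\,|\,R\in\CA^\lambda\}$. Let $\Gamma_\lambda$ be the ring of polynomials in the centers that are symmetric in strings of
equal color and length. Let $G=G_{n^1,1}*G_{n^2,1}*\cdots$, which has vertical degree $\sum_k\big(\frac12(n^k,n^k)-\rho\cdot n^k\big)$.
It suffices to prove that $G_\lambda\neq0$ and
\begin{equation}\label{eq:gordon}
  \{R_\lambda\,|\,R\in\CA^\lambda\}=G_\lambda\cdot\Gamma_\lambda\,.
\end{equation}

Specialize $G_{n^1,g_1}*G_{n^2,g_2}*\cdots$ to a configuration $\mu$ of type $(m^k)$. In a nonzero summand, the variables of each
string, read from top to bottom, belong to factors of strictly increasing index. Hence $n^1+\dots+n^k\leq m^1+\dots+m^k$ for all $k$.
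This means that the lengths of $\lambda$ dominate those of $\mu$ in each color, so $\mu\leq\lambda$. For $\mu=\lambda$, exactly one
summand survives: the $k$-th factor receives the $k$-th variable of each string. Thus $G_\lambda\ne0$, and our product specializes to
$G_\lambda\prod_kg_k$. The products $\prod_kg_k$ span $\Gamma_\lambda$, as one sees by taking power sums. This proves the inclusion
$\supset$ in~\eqref{eq:gordon}.

Now let $R\in\CA^\lambda$. The ratio $R_\lambda/G_\lambda$ has the required symmetry, so we must show that it has no poles. It has none
along $x_a=0$, because $G_\lambda$ has order $0$ there. The remaining zeros and poles come from pairs of strings $s=(z_1,\dots,z_m)$ and
$s'=(w_1,\dots,w_{m'})$, with centers $x$ and $x'$. Put $z_{m+1}=q^{-2}z_m$ and $w_{m'+1}=q^{-2}w_{m'}$. There are two kinds of
hypersurfaces $x=cx'$ to examine, and they are distinct since $t_h\ne1$ for loops.

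\medskip
\noindent
\emph{Case 1: $c\in t_hq^\BZ$, for an arrow $h$ from the color of $s$ to that of $s'$.} Exchanging $s$ and $s'$ if necessary, we may
assume that $|c|\leq1$. By Lemma~\ref{lem:poles}, $R_\lambda/\eta(s,s')$ has no pole on $x=cx'$. Up to a scalar, the relevant factor of
$G_\lambda/\eta(s,s')$ is
  $$\frac{\prod_{k>l}(qz_k-t_hw_l)}{\prod_{k\geq l}(z_k-qt_hw_l)}=
    \frac{\mathrm{const}}{\prod_{l\leq\min(m,m')}(z_m-qt_hw_l)}\,,$$
which has no zeros. So $R_\lambda/G_\lambda$ has no pole on $x=cx'$.

\medskip
\noindent
\emph{Case 2: $s,s'$ have the same color and $c\in q^\BZ$.} Say $m\leq m'$. The relevant factors of $G_\lambda$ telescope to
  $$\prod_{k=1}^m(z_k-w_{m'+1})(w_k-z_{m+1})\,,$$
a product of $2m$ pairwise non-proportional linear forms. When either of the two $k$-th forms vanishes, the variables of $s\sqcup s'$ can
be regrouped into strings of lengths $m+m'-k+1$ and $k-1$. This increases the sum of squares. So $R_\lambda$, which is regular along these
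hypersurfaces, vanishes on each of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kac}]
Hua's formula (\cite{H}, see~\cite{HLR} for this form) states that
  $$\sum_{n^1\geq n^2\geq\cdots}\ \prod_{k\geq1}\frac{y^{n^k}\,v^{\frac12(n^k,n^k)}}{(v;v)_{n^k-n^{k+1}}}
    =\Exp\left(\sum_{n\neq0}\frac{vA_n(v^{-1})}{1-v}\,y^n\right).$$
By Lemma~\ref{lem:gordon}, $\ch\CA$ is obtained from this series by the substitution $y^n\mapsto v^{-\rho\cdot n}y^n$. So for fixed $n$ and
$d\gg0$, the exponent of $y^nv^d$ in $\ch\CA$ is $A_n(1)$. By Lemma~\ref{lem:coideal}, the same is true for $\ch\CS_{>0}$, where this
exponent is $a_{n,d}$. The periodicity in Lemma~\ref{lem:mult} gives the claim for all $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quiver}}
\

A Borcherds datum is determined by the graded dimension of its Lie algebra. Indeed, the number of generators of degree $n$ is
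$\dim\fn_n$ minus the dimension, in that degree, of the Lie algebra defined by the generators of smaller height.

By~\cite{DHS}, $\fn_Q$ is the Lie algebra of a Borcherds datum, and $\dim\fn_{Q,n}=A_n(1)$. By~\eqref{eq:dim} and
Proposition~\ref{prop:kac}, the two sides of Theorem~\ref{thm:quiver} thus have the same graded dimension. It remains to see that
$\bigoplus_{p\cdot n\in\BZ}\fn_{Q,n}$ is again the Lie algebra of a Borcherds datum.

This follows from the characterization theorem of Borcherds (\cite{Bo1}, see also~\cite[Theorem 4.1]{J}). Over $\BR$, a Borcherds algebra
has an invariant form and a Chevalley involution, and the resulting contravariant form is positive definite on all root spaces. Conversely,
suppose that a $\BZ$-graded Lie algebra, whose degree zero part acts diagonalizably and whose other pieces are finite-dimensional, has these
structures. Then its positive part is generated by root vectors subject only to the relations~\eqref{eq:serre} at $q=1$, for the matrix of
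inner products of their roots. We apply this to the sum of the Cartan subalgebra and the root spaces of the degrees $n$ with $p\cdot n\in\BZ$,
graded by $|n|$. This subalgebra is stable under the Chevalley involution, so it inherits all the hypotheses. \qed

\medskip
We conclude with the resulting list for simply-laced quantum toroidal algebras. In type $A$, it recovers the description in~\cite{N1,N2}.

\begin{corollary}\label{cor:ade}
Let $Q$ be the affine quiver of a finite root system $\Phi$ of type $ADE$ and rank $r$. Suppose that $p\cdot\delta$ is rational, with
denominator $k$. Let $\Phi_1,\dots,\Phi_s$ be the irreducible components of $\{\alpha\in\Phi\,|\,kp\cdot\alpha\in\BZ\}$, and let $r_p$ be the
sum of their ranks. Then
  $$\CB_p\ \simeq\ U_q^+(\widehat\Phi_1)\otimes\dots\otimes U_q^+(\widehat\Phi_s)\otimes
    \BC\big[\,b_{l,j}\,\big|\,l\geq1,\ 1\leq j\leq r+1-r_p\,\big]\,.$$
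Here $U_q^+(\widehat\Phi_a)$ is the positive half of the untwisted quantum affine algebra of $\Phi_a$, with null root $k\delta$, and
$\deg b_{l,j}=lk\delta$. If $p\cdot\delta$ is irrational, then $\CB_p$ is the positive half of the quantum group of the finite system of real
roots $\alpha$ with $p\cdot\alpha\in\BZ$.
\end{corollary}

\begin{proof}
In the rational case, the condition $p\cdot(\alpha+j\delta)\in\BZ$ has a solution $j\in\BZ$ if and only if $kp\cdot\alpha\in\BZ$, and then $j$ is
unique modulo $k$. So the real roots on which $p$ is integral form the affinizations of $\Phi_1,\dots,\Phi_s$, each with null root $k\delta$.
These contribute $r_p$ to the dimension of $\fn_p$ in degree $lk\delta$, while the full dimension is $A_{lk\delta}(1)=r+1$. In the irrational
case, no multiple of $\delta$ occurs, and each $\alpha\in\Phi$ admits at most one $j$. Both claims now follow from Corollary~\ref{cor:affine}(a).
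\end{proof}


\begin{thebibliography}{FHHSY}

\bibitem[B]{B} J.~Beck, \emph{Convex bases of PBW type for quantum affine algebras}, Comm. Math. Phys. 165 (1994).

\bibitem[Bo1]{Bo1} R.~Borcherds, \emph{Generalized Kac-Moody algebras}, J. Algebra 115 (1988).

\bibitem[Bo2]{Bo2} R.~Borcherds, \emph{A characterization of generalized Kac-Moody algebras}, J. Algebra 174 (1995).

\bibitem[BCPS]{BCPS} A.~Borodin, I.~Corwin, L.~Petrov, T.~Sasamoto, \emph{Spectral theory for the $q$-Boson particle system}, Compos. Math. 151 (2015).

\bibitem[BD]{BD} T.~M.~Botta, B.~Davison, \emph{Okounkov's conjecture via BPS Lie algebras}, arXiv:2312.14008.

\bibitem[DHS]{DHS} B.~Davison, L.~Hennecart, S.~Schlegel Mejia, \emph{BPS algebras and generalised Kac-Moody algebras from 2-Calabi-Yau categories}, arXiv:2303.12592.

\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi, S.~Yanagida, \emph{A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials}, J. Math. Phys. 50 (2009).

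\bibitem[FT]{FT} B.~Feigin, A.~Tsymbaliuk, \emph{Bethe subalgebras of $U_q(\widehat{\mathfrak{gl}}_n)$ via shuffle algebras}, arXiv:1504.01696.

\bibitem[HLR]{HLR} T.~Hausel, E.~Letellier, F.~Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. 177 (2013).

\bibitem[HO]{HO} G.~Heckman, E.~Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. 145 (1997).

\bibitem[H]{H} J.~Hua, \emph{Counting representations of quivers over finite fields}, J. Algebra 226 (2000).

\bibitem[JN1]{JN1} S.~Jindal, A.~Negu\c{t}, \emph{$K$-theoretic Hall algebras and Coulomb branches}, arXiv:2605.19487.

\bibitem[JN2]{JN2} S.~Jindal, A.~Negu\c{t}, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.

\bibitem[J]{J} E.~Jurisich, \emph{Generalized Kac-Moody Lie algebras, free Lie algebras and the structure of the Monster Lie algebra}, J. Pure Appl. Algebra 126 (1998).

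\bibitem[K]{K} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press (1990).

\bibitem[Ka]{Ka} S.-J.~Kang, \emph{Quantum deformations of generalized Kac-Moody algebras and their modules}, J. Algebra 175 (1995).

\bibitem[KT]{KT} S.-J.~Kang, T.~Tanisaki, \emph{Universal $R$-matrices and the center of the quantum generalized Kac-Moody algebras}, Hiroshima Math. J. 27 (1997).

\bibitem[KKMT]{KKMT} S.~Khomych, N.~Korniichuk, K.~Molokanov, A.~Tsymbaliuk, \emph{Standard Lyndon loop words: weighted orders}, arXiv preprint (2024).

\bibitem[LR]{LR} P.~Lalonde, A.~Ram, \emph{Standard Lyndon bases of Lie algebras and enveloping algebras}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem[L]{L} B.~Leclerc, \emph{Dual canonical bases, quantum shuffles and $q$-characters}, Math. Z. 246 (2004).

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser (1993).

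\bibitem[MO]{MO} D.~Maulik, A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[MW]{MW} D.~Muthiah, A.~Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.

\bibitem[N1]{N1} A.~Negu\c{t}, \emph{Quantum toroidal and shuffle algebras}, Adv. Math. 372 (2020).

\bibitem[N2]{N2} A.~Negu\c{t}, \emph{Quantum algebras and cyclic quiver varieties}, PhD thesis, Columbia University (2015).

\bibitem[N3]{N3} A.~Negu\c{t}, \emph{Shuffle algebras for quivers and wheel conditions}, J. Reine Angew. Math. 795 (2023).

\bibitem[N4]{N4} A.~Negu\c{t}, \emph{Shuffle algebras for quivers and $R$-matrices}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[N5]{N5} A.~Negu\c{t}, \emph{Quantum loop groups for symmetric Cartan matrices}, arXiv:2207.05504.

\bibitem[N6]{N6} A.~Negu\c{t}, \emph{Characters of quantum loop algebras}, arXiv:2503.17518.

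\bibitem[NT]{NT} A.~Negu\c{t}, A.~Tsymbaliuk, \emph{Quantum loop groups and shuffle algebras via Lyndon words}, Adv. Math. 439 (2024).

\bibitem[OS]{OS} A.~Okounkov, A.~Smirnov, \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. 229 (2022).

\bibitem[SV]{SV} O.~Schiffmann, E.~Vasserot, \emph{Cohomological Hall algebras of quivers and Yangians}, arXiv:2312.15803.

\bibitem[SVdB]{SVdB} B.~Sevenhant, M.~Van den Bergh, \emph{A relation between a conjecture of Kac and the structure of the Hall algebra}, J. Pure Appl. Algebra 160 (2001).

\bibitem[TV]{TV} V.~Tarasov, A.~Varchenko, \emph{Geometry of $q$-hypergeometric functions, quantum affine algebras and elliptic quantum groups}, Ast\'erisque 246 (1997).

\bibitem[Z]{Z} T.~Zhu, \emph{Maulik-Okounkov quantum loop groups and Drinfeld double of preprojective $K$-theoretic Hall algebras}, arXiv preprint (2025).

\end{thebibliography}

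\end{document}
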